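# The current of the open asymmetric simple exclusion process: an exact formula in the fan and shock regions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2012, Gorissen, Lazarescu, Mallick and Vanderzande predicted that the cumulant generating function of the current in the asymmetric simple exclusion process with open boundaries (open ASEP) is given, at every system size, by a nonlinear integral equation built on the Askey–Wilson weight. We prove this formula in both the fan and the shock region. We also obtain a new formula of the same type for the stochastic six-vertex model on a strip. In the maximal current phase the equation is shown to hold for every positive value of the counting parameter. We then determine the asymptotics of all current cumulants of open ASEP throughout the phase diagram, including the coexistence line and the window around the triple point. This last step adapts the analysis of Askey–Wilson signed measures by Wang and Yang.

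## 1 Introduction and main results

### 1.1 Preface

The stationary measure of open ASEP is by now well understood. The matrix product ansatz [DEHP] leads to Askey–Wilson integrals [USW, BW], and in the shock region these are integrals against signed measures [WWY]. Wang and Yang [WY] used the signed measures to find the stationary fluctuations near the triple point. Sharp approximations of the stationary measure were recently obtained in [SY].

The number of particles that cross the system in a long time is harder to study, because the stationary measure determines only its mean. For the totally asymmetric process, Derrida, Evans and Mallick [DEM] computed the variance, and Lazarescu and Mallick [LM] proposed a formula for all cumulants; see also [CN]. Gorissen, Lazarescu, Mallick and Vanderzande [GLMV] extended the formula to all five rates and checked it on systems with at most seven sites. Lazarescu and Pasquier [LP] then derived it from an infinite-dimensional $Q$-operator in the maximal current phase, and passed to the other phases by a prescription for the contours. That derivation is at the physics level of rigor; see the remarks in [L, Section V.2.4].

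Barraquand and Le Doussal [BLD] take the formula as a starting point for predictions on the open KPZ equation, and they suggest finding an analogue for the stochastic six-vertex model. The closest rigorous result known to us is [CDZ]. It gives the order $L^{-1/2}$ of the asymptotic variance of the open KPZ equation on $[0,L]$ in the maximal current phase.

This paper proves the formula of [GLMV], finds its six-vertex analogue, and derives from it the asymptotics of the current cumulants in every phase.

### 1.2 Open ASEP and the six-vertex model on a strip

Fix
$$A,C\ge0,\qquad B,D\in(-1,0],\qquad q\in[0,1).$$
In the open ASEP on $\{1,\dots,n\}$, particles jump to empty neighboring sites at rate $1$ to the right and rate $q$ to the left. At site $1$ they enter at rate $\alpha$ and leave at rate $\gamma$. At site $n$ they leave at rate $\beta$ and enter at rate $\delta$. Here
$$\alpha=\frac{1-q}{(1+C)(1+D)},\quad \gamma=-CD\alpha,\quad \beta=\frac{1-q}{(1+A)(1+B)},\quad \delta=-AB\beta. \tag{1.1}$$
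This parameterizes all rates with $\alpha,\beta>0$ and $\gamma,\delta\ge0$.

The maximal current phase is $A,C<1$. The high and low density phases are $A>\max(1,C)$ and $C>\max(1,A)$, and they meet on the coexistence line $A=C>1$. The fan and shock regions are $AC<1$ and $AC>1$.

The stochastic six-vertex model on a strip [Y], read along horizontal lines, is a discrete-time chain on $\{0,1\}^n$ with one more parameter $\kappa\in(0,1)$. Put
$$\alpha'=\frac{1-\kappa^2}{(1+\kappa C)(1+\kappa D)},\qquad \beta'=\frac{1-\kappa^2}{(1+\kappa A)(1+\kappa B)},\qquad p'=\frac{1-\kappa^2}{1-q\kappa^2}.$$
One time step consists of the following updates, in this order.

- At site $1$, a particle enters with probability $\alpha'$ or leaves with probability $-CD\alpha'$.
- On the bonds $(1,2),\dots,(n-1,n)$ in turn, $10$ becomes $01$ with probability $p'$, and $01$ becomes $10$ with probability $qp'$.
- At site $n$, a particle leaves with probability $\beta'$ or enters with probability $-AB\beta'$.

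We assume that the four boundary probabilities are less than $1$, so that the chain is irreducible and aperiodic. To treat both models together we set
$$(\kappa,\nu)=(1,\,1-q)\ \text{ for open ASEP},\qquad \nu=1-\kappa^2\ \text{ for the six-vertex model}.$$

Let $N_t$ be the net number of particles that have entered at site $1$ by time $t$, and let
$$\Lambda_n(\mu)=\lim_{t\to\infty}\frac1t\log\mathbb E\,e^{\mu N_t},\qquad E_{n,k}=\Lambda_n^{(k)}(0).$$
By the Perron–Frobenius theorem, $\Lambda_n$ is real analytic on $\mathbb R$ and does not depend on the initial configuration. The $k$-th cumulant of $N_t$ equals $tE_{n,k}+O(1)$. Thus $E_{n,1}$ is the mean current and $E_{n,2}$ is the diffusion constant.

### 1.3 Main results

Write $(x_1,\dots,x_k)_\infty=\prod_i\prod_{j\ge0}(1-x_iq^j)$. Let $\mathcal Q=\{q^{-\ell}:\ell\ge0\}$, with $\mathcal Q=\{1\}$ when $q=0$. Set
$$h(z)=(Az,Bz,Cz,Dz)_\infty,\qquad w(z)=\frac{(z^2,z^{-2})_\infty}{h(z)h(1/z)},$$
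$$\omega(z)=(1+\kappa z)(1+\kappa/z),\qquad F(z)=\omega(z)^n\,w(z).$$
The function $w$ is the Askey–Wilson weight.

**Definition 1.1.** Let $\Omega\subset\mathbb C$ be a bounded open set with piecewise smooth boundary $\Gamma$, which agrees with the unit disc near $-1$. We call $\Omega$ *admissible* if

- (a) $z\mapsto1/z$ maps $\Omega$ onto the complement of $\overline\Omega$ in the Riemann sphere;
- (b) $q\overline\Omega\subset\Omega$;
- (c) $\Omega$ contains $A$, $C$ and the interval $(-1,0]$.

The set $\Omega$ need not be connected. When $A,C<1$ the unit disc is admissible. With $\Gamma$ positively oriented, define
$$\langle f\rangle=\oint_\Gamma f(z)\frac{dz}{2\pi iz},\qquad \mathsf k(z,y)=\sum_{j\ge1}\Big(\frac{q^jz}{y-q^jz}+\frac{q^jy}{z-q^jy}\Big),$$
and $(\mathsf kf)(z)=\langle \mathsf k(z,\cdot)f\rangle$. For small $\zeta\in\mathbb C$, the equation
$$Y=\log\big(1+\zeta F e^{-\mathsf kY}\big)\quad\text{on }\Gamma \tag{1.2}$$
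has a unique small solution $Y=Y_\zeta$ (Lemma 2.2).

**Theorem 1.2.** *Consider open ASEP or the six-vertex model on a strip, with any $n\ge1$. Assume $A^2,C^2,AC,ABCD\notin\mathcal Q$.*

*(i) Admissible sets exist. For each of them $\langle F\rangle\neq0$, and for all small $\zeta$,*
$$\mu=\frac12\langle Y_\zeta\rangle\qquad\Longrightarrow\qquad\Lambda_n(\mu)=\frac\nu2\Big\langle \frac{Y_\zeta}{\omega}\Big\rangle. \tag{1.3}$$

*(ii) Let $A,C<1$ and let $\Gamma$ be the unit circle. For every $\mu>0$ there is exactly one pair $(\zeta,Y)$, with $\zeta>0$ and $Y$ real and continuous, that solves (1.2) and satisfies $\langle Y\rangle=2\mu$. For this pair, $\Lambda_n(\mu)=\frac\nu2\langle Y/\omega\rangle$.*

For open ASEP, (1.3) is the formula of [GLMV], where the unknown function is $-Y/2$. Expanding to second order gives
$$E_{n,1}=\nu\frac{\langle F/\omega\rangle}{\langle F\rangle},\qquad E_{n,2}=\frac2{\langle F\rangle^2}\Big\langle\Big(E_{n,1}-\frac\nu\omega\Big)\big(F^2+2F\,\mathsf kF\big)\Big\rangle .$$
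The excluded parameters form a nowhere dense set, and the cumulants there are obtained by continuity.

The second theorem concerns open ASEP as $n\to\infty$, with $q,B,D$ fixed. Near the maximal current phase we let $A$ and $C$ vary as follows.

**Assumption 1.3.** Either $\sqrt n(1-A_n)\to\mathsf a\in\mathbb R$, or $A_n$ converges to a limit less than $1$, in which case we put $\mathsf a=\infty$. The same holds for $C_n$, with $\mathsf c$ in place of $\mathsf a$.

Define
$$\Phi(x)=\frac{-x^2e^{x^2/4}}{(\mathsf a^2-x^2)(\mathsf c^2-x^2)},$$
omitting a factor of the denominator when its parameter is infinite.

Suppose first that $\mathsf a$, $\mathsf c$ and $\mathsf a+\mathsf c$ are nonzero. Let $\mathcal C$ be the imaginary axis, oriented upwards, together with a small clockwise circle around each negative point of $\{\mathsf a,\mathsf c\}$ and a small counterclockwise circle around its opposite. Define $G_{\mathsf a,\mathsf c}$ near $0$ by eliminating $\zeta$ from
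$$\sigma=\frac12\int_{\mathcal C}\log(1+\zeta\Phi(x))\frac{dx}{2\pi i},\qquad G_{\mathsf a,\mathsf c}(\sigma)=-\frac1{32}\int_{\mathcal C}x^2\log(1+\zeta\Phi(x))\frac{dx}{2\pi i}. \tag{1.4}$$
For the other values of $\mathsf a,\mathsf c$, put $G^{(k)}_{\mathsf a,\mathsf c}(0)=\lim_{\eta\to0}G^{(k)}_{\mathsf a+\eta,\mathsf c+\eta}(0)$. The existence of this limit is part of the theorem.

**Theorem 1.4.** *For open ASEP and every $k\ge1$, the following hold as $n\to\infty$.*

*(i) (High and low density phases.) Let $A\ne C$ be fixed, with $M=\max(A,C)>1$. Then for some $c>0$,*
$$E_{n,k}=(1-q)\frac{d^k}{d\mu^k}\Big|_{\mu=0}\frac1{1+Me^{-\mu}}+O(e^{-cn}).$$

*(ii) (Coexistence line.) Let $A=C>1$ be fixed and $b=(A-1)/(A+1)$. Define $G_A$ near $0$ by*
$$G_A(\sigma)=\frac{A(A-1)}{(1+A)^3}\Big(\frac{\sigma^2}4-y^2\Big),\qquad \sigma=2y\tan\frac{by}2.$$
*Then*
$$n^{2-k}\Big(\frac{E_{n,k}}{1-q}-\frac{A}{(1+A)^2}\mathbf 1_{k=1}\Big)\to G_A^{(k)}(0).$$

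*(iii) (Maximal current phase, its boundary, and the triple point.) Under Assumption 1.3,*
$$n^{(3-k)/2}\Big(\frac{E_{n,k}}{1-q}-\frac14\mathbf 1_{k=1}\Big)\to G_{\mathsf a,\mathsf c}^{(k)}(0).$$

No parameter values are excluded in Theorem 1.4. For example, in the maximal current phase and on the coexistence line respectively,
$$E_{n,2}\sim(1-q)\frac{3\sqrt{2\pi}}{64\sqrt n}\qquad\text{and}\qquad E_{n,2}\to\frac23(1-q)\frac{A(A-1)}{(1+A)^3}.$$

The use of the Askey–Wilson signed measure follows the scheme of [WY]. The atoms that appear outside the maximal current phase are kept and rescaled together with the edge of the continuous part. Degenerate parameters are treated afterwards by a continuity argument.

Two changes are needed for the current. First, (1.2) is nonlinear and produces poles of all orders, so the atoms must be replaced by suitably nested circles. Second, the stochastic comparison used in [WY] does not control cumulants, so we use the maximum principle instead.

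**Remark 1.5.** The commuting transfer matrices are Sklyanin's [S], in the form given in [CRV]. Functional relations like those of Proposition 3.1 are the basis of the off-diagonal Bethe ansatz [CYSW]. The passage from a Wronskian identity to an integral equation is due to Prolhac [P] on the ring and to [LP] on the interval. Our contribution is to construct the solution of Baxter's equation directly from one eigenvalue and to show that it is entire. This needs no $Q$-operator and no completeness of the Bethe ansatz, and it works in every phase.

**Remark 1.6.** The limit in Theorem 1.4(i) was predicted by de Gier and Essler [dGE]. For predictions on the coexistence line and in the maximal current phase see [DEM, LM, GLMV, L]. The functions (1.4) appear, up to scaling, in [GP] and [BLD], where they are proposed as the cumulant generating functions of the KPZ fixed point on an interval.

**Remark 1.7.** Outside the setting of Theorem 1.2(ii), we prove the integral equation only near $\mu=0$. This determines the analytic function $\Lambda_n$, but we do not claim that the same contour works for all $\mu$.

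### 1.4 Outline of the rest of the paper

Section 2 constructs the contours and solves (1.2). Section 3 derives functional relations for the transfer matrix, with one computation deferred to Appendix A. Sections 4 and 5 prove Theorems 1.2 and 1.4.

## 2 Askey–Wilson signed measures as contour integrals

From now on $A$ and $C$ may be complex. Definition 1.1 is unchanged, and admissibility of a given set is an open condition on $(A,C,q)$.

If $\Omega$ is admissible, then $Aq^j,Bq^j,Cq^j,Dq^j\in\Omega$ for all $j\ge0$. Hence $h$ has no zero in $\overline\Omega$, and $F$ is holomorphic near $\Gamma$. By (a), $\langle f(1/\cdot)\rangle=\langle f\rangle$.

**Lemma 2.1.** *Suppose that each of $A,C$ is zero or has argument in $(-\pi/4,\pi/4)$, and that $A^2,C^2,AC\notin\mathcal Q$. Then an admissible set exists.*

*Proof.* Let $S$ be the finite set of those points $Aq^j,Cq^j$, $j\ge0$, that have modulus at least $1$. For $s\in S$ put $D_s=\{z:|\log(z/s)|<\varepsilon/|s|\}$. With $\mathbb D$ the unit disc, let
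$$\Omega=\Big(\mathbb D\cup\bigcup_{s\in S}D_s\Big)\setminus\bigcup_{s\in S}\overline{D_s^{-1}} .$$
By assumption, no point $Aq^j$ or $Cq^j$ is the inverse of a point of $S$. So for small $\varepsilon$ the closed discs $\overline{D_s}$, $\overline{D_s^{-1}}$ are pairwise disjoint, and (a) and (c) hold.

We check (b). If $qs\in S$, then $q\overline{D_s}\subset D_{qs}$. Otherwise $q\overline{D_s}$ lies in $\mathbb D$, away from the removed discs. Finally, suppose $|z|\le1$ and $qz\in\overline{D_s^{-1}}$. Then $1/z\in q\overline{D_s}$ has modulus at least $1$. This forces $qs\in S$ and $z\in D_{qs}^{-1}$, so $z\notin\overline\Omega$. ∎

Put $Z_n=\langle\omega^nw\rangle$. By Cauchy's theorem, $Z_n$ does not depend on the admissible set. For real parameters with simple poles, $Z_n/Z_0$ is the integral of $(1+\kappa^2+2\kappa y)^n$ against the Askey–Wilson signed measure of [WWY]. The unit circle gives its continuous part and the small circles give its atoms.

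We use two known evaluations. The first is the Askey–Wilson integral [AW]:
$$Z_0=\frac{2\,(ABCD)_\infty}{(q,AB,AC,AD,BC,BD,CD)_\infty}. \tag{2.1}$$
The second is the moment formula of Corteel and Williams [CW]. For $\kappa=1$ it reads
$$Z_n=\frac{2\,(ABCDq^n)_\infty}{(q,AB,AC,AD,BC,BD,CD)_\infty}\Big(\frac{1-q}{\alpha\beta}\Big)^n\mathsf Z_n, \tag{2.2}$$
where $\mathsf Z_n$, the partition function of staircase tableaux, is a polynomial in $\alpha,\beta,\gamma,\delta,q$. Both identities extend from $|A|,|C|<1$ to the setting of Lemma 2.1 by analytic continuation.

**Lemma 2.2.** *Let $\Psi$ be continuous on $\Gamma$ and $0<\lambda\le1$. Suppose that $|\Psi|\le K$ on $\Gamma$, that $|\mathsf k|\le K$ on $\Gamma\times\Gamma$, and that $\int_\Gamma|\Psi|\,|dz/z|\le K\lambda$. There are $\zeta_0,K'>0$, depending only on $K$, such that for $|\zeta|\le\zeta_0$ the equation $Y=\log(1+\zeta\Psi e^{-\mathsf kY})$ has exactly one solution with $\|\mathsf kY\|_\infty\le1$. It is holomorphic in $\zeta$ and satisfies*
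$$|Y|\le K'|\zeta\Psi|,\qquad |Y-\log(1+\zeta\Psi)|\le K'\lambda|\zeta\Psi|.$$
*If $\Psi(z)=\Psi(1/z)$, then $Y(z)=Y(1/z)$.*

*Proof.* Choose $\zeta_0$ with $e\zeta_0K\le1/2$. On the unit ball of $C(\Gamma)$, the map $V\mapsto\mathsf k\log(1+\zeta\Psi e^{-V})$ has norm and Lipschitz constant at most $K''\lambda|\zeta|$, where $K''=K''(K)$. After decreasing $\zeta_0$, it is a contraction of this ball. Its fixed point $V=\mathsf kY$ is a uniform limit of holomorphic functions of $\zeta$, and $\|V\|_\infty\le K''\lambda|\zeta|$. The two bounds follow. The symmetry follows from uniqueness and $\mathsf k(1/z,1/y)=\mathsf k(z,y)$. ∎

In particular $Y_\zeta=\zeta F+O(\zeta^2)$. If $Z_n\ne0$, then (1.3) defines a holomorphic function of $\mu$ near $0$. Its Taylor coefficients are finite sums of iterated contour integrals divided by powers of $Z_n$. They are therefore continuous in all parameters and holomorphic in $A,C$.

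## 3 Functional relations for the transfer matrix

In this section $0<q<1$ and $\xi=e^\mu$. Matrices act on column vectors, the basis of $\mathbb C^2$ is $(0,1)$, and that of $\mathbb C^2\otimes\mathbb C^2$ is $(00,01,10,11)$.

### 3.1 The double-row transfer matrix

Let
$$\mathsf m=\begin{pmatrix}0&0&0&0\\0&-q&1&0\\0&q&-1&0\\0&0&0&0\end{pmatrix},\qquad \mathsf b=\begin{pmatrix}-1&-CD/\xi\\ \xi&CD\end{pmatrix},\qquad \bar{\mathsf b}=\begin{pmatrix}AB&1\\-AB&-1\end{pmatrix}.$$
For open ASEP, $\Lambda_n(\mu)$ is the top eigenvalue of the tilted generator
$$\mathsf M=\alpha\mathsf b_1+\sum_{j<n}\mathsf m_{j,j+1}+\beta\bar{\mathsf b}_n.$$
Define
$$\check R(x)=(1-qx)+(1-x)\mathsf m,$$
$$K(z)=(1-Cz)(1-Dz)+(1-z^2)\mathsf b,\qquad \bar K(z)=(1-Az)(1-Bz)+(1-z^2)\bar{\mathsf b}.$$
Let $r(x)$, $\ell(z)$ and $\bar\ell(z)$ be these three matrices divided by their respective scalar terms. At $\xi=1$ their columns sum to one. Since $\mathsf m^2=-(1+q)\mathsf m$, $\mathsf b^2=-(1-CD)\mathsf b$ and $\bar{\mathsf b}^2=-(1-AB)\bar{\mathsf b}$, we have
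$$r(x)r(1/x)=I,\qquad \ell(z)\ell(1/z)=\bar\ell(z)\bar\ell(1/z)=I. \tag{3.1}$$
For the six-vertex model, $e^{\Lambda_n(\mu)}$ is the top eigenvalue of
$$\mathsf U=\bar\ell_n(-\kappa)\,r_{n-1,n}(\kappa^2)\cdots r_{12}(\kappa^2)\,\ell_1(-\kappa).$$

Put $\tilde K(z)=\mathrm{diag}(1,q^{-1})\bar K(qz)$. Comparing the four entries gives
$$\mathrm{tr}_2\big(\tilde K_2(z)\check R_{12}(z^2)\big)=(1-q^2z^2)\bar K_1(z). \tag{3.2}$$
Let $R=P\check R$, where $P$ exchanges the two tensor factors. Introduce an auxiliary copy of $\mathbb C^2$, labeled $0$. For $\theta_1,\dots,\theta_n\in\mathbb C^*$ define
$$T(z)=(1-qz^2)\,\mathrm{tr}_0\big[\tilde K_0(z)\,R_{0n}(z/\theta_n)\cdots R_{01}(z/\theta_1)\,K_0(z)\,R_{10}(z\theta_1)\cdots R_{n0}(z\theta_n)\big].$$
This is a matrix polynomial of degree at most $2n+6$.

We quote the following standard facts; see [S], [CRV, Section 2] and, for $\xi\ne1$, also [FV, Section 1.3]. The matrix $R$ satisfies the Yang–Baxter equation
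$$R_{12}(x/y)R_{13}(x)R_{23}(y)=R_{23}(y)R_{13}(x)R_{12}(x/y).$$
The matrices $K$ and $\tilde K$ solve the reflection equation and its dual, for all values of $A,B,C,D,\xi$. Consequently
$$T(z)T(z')=T(z')T(z)\quad\text{for all }z,z'. \tag{3.3}$$
Our matrices are those of the references up to scalar factors and the signs of $A,B,C,D$.

### 3.2 The relations

For a polynomial $f$ of degree at most $2n+6$, write
$$f^\dagger(z)=-(qz^2)^{n+3}f\big(1/(qz)\big).$$
This operation is an involution. Put $\rho=ABCDq^{n-1}$ and
$$p(z)=(1-Az)(1-Bz)(1-Cz)(1-Dz),\qquad \chi(z)=(1-z^2)\prod_j(1-z/\theta_j)(1-z\theta_j),$$
$$a(z)=p(z)\chi(qz),\qquad d(z)=a^\dagger(z)=q^{n+3}z^4p\big(1/(qz)\big)\chi(z).$$
Note that $a(0)=1$ and $d(0)=\rho$. Let $\mathbf 1$ be the row vector of ones.

**Proposition 3.1.** *The following hold.*

1. *$T^\dagger=T$.*
2. *$T(0)=(\xi+\rho/\xi)I$.*
3. *The Laurent polynomial $T(z)T(1/z)-a(z)a(1/z)I$ is divisible by $\chi(z)$.*
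4. *If $\xi=1$, then $\mathbf 1T(z)=(a(z)+d(z))\mathbf 1$.*
5. *Let all $\theta_j=-1/\kappa$. If $\kappa<1$, then $T(-\kappa)/a(-\kappa)=\mathsf U$. If $\kappa=1$, then $(T/a)(-1)=I$ and $(T/a)'(-1)=2\mathsf M/(1-q)$.*

*Proof.* Part 1 is proved in Appendix A.

For part 2, write $R_{0j}$ and $R_{j0}$ as $2\times2$ matrices in the space $0$. With $\sigma^+=|1\rangle\langle0|$ and $\sigma^-=|0\rangle\langle1|$ acting on site $j$,
$$R_{0j}(x)=\begin{pmatrix}\mathrm{diag}(1-qx,\,q-qx)&(1-q)x\sigma^+\\(1-q)\sigma^-&\mathrm{diag}(1-x,\,1-qx)\end{pmatrix},$$
$$R_{j0}(x)=\begin{pmatrix}\mathrm{diag}(1-qx,\,1-x)&(1-q)\sigma^+\\(1-q)x\sigma^-&\mathrm{diag}(q-qx,\,1-qx)\end{pmatrix}. \tag{3.4}$$
At $x=0$ these are lower and upper triangular, and $K_{00}(0)=0$. Hence the product following $\tilde K_0$ in the definition of $T(0)$ has entries $0$, $-CDq^n/\xi$ and $\xi$ in positions $00$, $01$ and $10$. Since $\tilde K_{11}(0)=0$, $\tilde K_{01}(0)=1$ and $\tilde K_{10}(0)=-AB/q$, part 2 follows.

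Next, moving the permutations $P$ through the product gives
$$\frac{T(z)}{a(z)}=\mathrm{tr}_0\big[\mathcal K_0(z)\,r_{n0}(z/\theta_n)\,V(z)\,r_{n0}(z\theta_n)\big], \tag{3.5}$$
where
$$V(z)=r_{n-1,n}(z/\theta_{n-1})\cdots r_{12}(z/\theta_1)\,\ell_1(z)\,r_{12}(z\theta_1)\cdots r_{n-1,n}(z\theta_{n-1})$$
and
$$\mathcal K(z)=\frac{(1-qz^2)\tilde K(z)}{(1-Az)(1-Bz)(1-q^2z^2)}.$$
By (3.2), $\mathrm{tr}_0[\mathcal K_0(z)r_{n0}(z^2)]=\bar\ell_n(z)$. Since $r(1)=I$, we obtain
$$\frac Ta(\theta_n)=V(\theta_n)\bar\ell_n(\theta_n),\qquad \frac Ta(1/\theta_n)=\bar\ell_n(1/\theta_n)V(1/\theta_n),\qquad \frac Ta(\pm1)=I. \tag{3.6}$$
The last identity uses (3.1) and $\ell(\pm1)=\bar\ell(\pm1)=I$.

We prove parts 3 and 4 for generic parameters. They then hold for all parameters by continuity. By the Yang–Baxter equation, conjugation by $r_{j,j+1}(\theta_{j+1}/\theta_j)$ exchanges $\theta_j$ and $\theta_{j+1}$ in $T(z)$. This matrix fixes $\mathbf 1$ and does not depend on $z$. So the consequences of (3.6) drawn below hold at every $\theta_j$.

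By (3.1) and (3.6), the expression in part 3 vanishes at $\theta_j^{\pm1}$ and at $\pm1$. These are the zeros of $\chi$, and they are simple. This proves part 3.

For part 4, let $\Delta=\mathbf 1T-(a+d)\mathbf 1$, so that $\Delta^\dagger=\Delta$. It vanishes at $0$ by part 2. It vanishes at the $\theta_j$ and at $\pm1$ by (3.6), since $d$ is zero there. The symmetry $\Delta^\dagger=\Delta$ gives further zeros at $1/(q\theta_j)$, $\pm1/q$ and $\pm q^{-1/2}$. This makes $2n+7$ zeros, so $\Delta=0$.

For $\kappa<1$, part 5 is the second identity in (3.6). For $\kappa=1$, every $r$ and $\ell$ in (3.5) equals $I$ at $z=-1$, and $\mathrm{tr}\,\mathcal K(-1)=1$. At this point the derivatives of $r(-z)$, $r(z^2)$, $\ell(z)$ and $\bar\ell(z)$ are $(1-q)^{-1}$ times $\mathsf m$, $2\mathsf m$, $2\alpha\mathsf b$ and $2\beta\bar{\mathsf b}$. The two factors $r_{n0}$ thus contribute as $r_{n0}(z^2)$ would, and together with $\mathcal K$ they give $\bar\ell_n'(-1)$. Summing all contributions gives $2\mathsf M/(1-q)$. ∎

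## 4 Proof of the exact formula

We prove a version for complex parameters, which is needed in Section 5. Suppose that at $\xi=1$ the eigenvalue $0$ of $\mathsf M$ is algebraically simple, or in the six-vertex case the eigenvalue $1$ of $\mathsf U$. Then it continues holomorphically in $\mu$, and this defines $\Lambda_n$ near $0$.

**Proposition 4.1.** *Let $A,C\in\mathbb C$, let $\Omega$ be admissible, and suppose that the eigenvalue above is simple. Then $\Lambda_n'(0)Z_n=\nu Z_{n-1}$. If $Z_n\ne0$, then (1.3) holds.*

The proof has three steps.

1. We construct an entire solution of Baxter's equation.
2. We compute its Wronskian and turn the result into (1.2).
3. We remove by continuity the following assumption, which is in force until Section 4.3:

$$q>0,\qquad \kappa\notin\{q,\sqrt q\},\qquad \rho q^j\ne1\ \text{ for all } j\ge1. \tag{4.1}$$

Take all $\theta_j=-1/\kappa$, so that $\chi(z)=\kappa^{-n}z^n\omega(z)^n(1-z^2)$. By (4.1), $\chi(z)$ and $\chi(qz)$ have no common zero.

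By (3.3) and Proposition 3.1(5), $T(z)$ commutes with $\mathsf M$ or $\mathsf U$. Hence it acts on our simple eigenvector by a scalar $t(z)$. This is a polynomial in $z$, holomorphic in $\xi$ near $1$. It inherits parts 1–3 of Proposition 3.1. At $\xi=1$ the eigenvector is not annihilated by $\mathbf 1$, because the eigenvalue is algebraically simple. So $t=a+d$ at $\xi=1$.

### 4.1 An entire solution of Baxter's equation

**Lemma 4.2.** *For $\xi$ near $1$ there is an entire function $f$ with $f(0)=1$ such that $u=f/h$ satisfies*
$$t(z)u(qz)=\xi a(z)u(z)+\xi^{-1}d(z)u(q^2z). \tag{4.2}$$
*It is jointly holomorphic in $(z,\xi)$, and $u\equiv1$ when $\xi=1$.*

*Proof.* Since $h(z)=p(z)h(qz)$, equation (4.2) is equivalent to
$$\xi\chi(qz)f(z)=t(z)f(qz)-\xi^{-1}d(z)p(qz)f(q^2z). \tag{4.3}$$
Write $f=\sum_j f_jz^j$. The constant terms agree because $t(0)=\xi+\rho/\xi$. For $j\ge1$, the equation expresses $(1-q^j)(\xi-\rho q^j/\xi)f_j$ as a linear combination, with bounded coefficients, of the preceding $2n+10$ coefficients of $f$.

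By (4.1), the factor in front of $f_j$ is bounded away from zero, uniformly in $j$ and in $\xi$ near $1$. So the series is unique and converges on a disc that does not depend on $\xi$. At $\xi=1$ the function $u\equiv1$ solves (4.2), so $f=h$.

Now suppose $f$ is holomorphic on $|z|<R_0$. We use (4.3) to extend it to $|z|<R_0/q$. Put $y=qz$. We must show that the right side of (4.3) is divisible by $\chi(y)$ near each zero of $\chi$ in $|y|<R_0$. Since $t^\dagger=t$ and $a^\dagger=d$, that right side equals
$$-(y^2/q)^{n+3}\big[t(1/y)f(y)-\xi^{-1}a(1/y)p(y)f(qy)\big].$$
Equation (4.3) at the point $y$ gives $\xi\chi(qy)f(y)\equiv t(y)f(qy)$ modulo $\chi(y)$, because $\chi$ divides $d$. Multiplying the bracket by $\xi\chi(qy)$, which does not vanish at the zero in question, we obtain
$$\big[t(1/y)t(y)-a(1/y)a(y)\big]f(qy)\quad\text{modulo }\chi(y).$$
This is zero by Proposition 3.1(3). Iterating the extension shows that $f$ is entire, and each step preserves joint holomorphy. ∎

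### 4.2 The Wronskian and the integral equation

**Lemma 4.3.** *There is a holomorphic function $\zeta=\zeta(\mu)$ with $\zeta(0)=0$ such that*
$$\xi^2u(z)u(1/z)-u(qz)u(q/z)=\zeta F(z). \tag{4.4}$$

*Proof.* Call the left side $\mathcal W(z)$. Evaluate (4.2) at $1/(qz)$ and multiply by $-(qz^2)^{n+3}$. This gives
$$t(z)u(1/z)=\xi d(z)u\big(1/(qz)\big)+\xi^{-1}a(z)u(q/z).$$
Eliminating $t$ between this equation and (4.2), we find $a(z)\mathcal W(z)=d(z)\mathcal W(qz)$.

The function $F$ satisfies the same relation. Indeed, with $\vartheta(x)=(x,q/x)_\infty$,
$$F(z)=\frac{\kappa^nz^{-n}\chi(z)\vartheta(z^{-2})}{h(z)h(1/z)},\qquad \vartheta(x/q^2)=q^{-3}x^2\vartheta(x),$$
and so $F(qz)/F(z)=a(z)/d(z)$. Therefore $\mathcal W/F$ is meromorphic on $\mathbb C^*$ and invariant under both $z\mapsto qz$ and $z\mapsto1/z$.

By Lemma 4.2, $h(z)h(1/z)\mathcal W(z)$ is holomorphic on $\mathbb C^*$. So $\mathcal W/F$ can have poles only at zeros of $\omega(z)^n(z^2,z^{-2})_\infty$. By periodicity it suffices to look at $|z|<\kappa$. There these zeros are simple and lie at points $z_0$ with $z_0^2\in q^{\mathbb Z}$.

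Near such a point, $\mathcal W/F$ is invariant under $z\mapsto z_0^2/z$. This involution fixes $z_0$ and has derivative $-1$ there, which rules out a simple pole. So $\mathcal W/F$ is holomorphic on the torus $\mathbb C^*/q^{\mathbb Z}$, and hence constant. At $\xi=1$ we have $\mathcal W=0$. ∎

As $\xi\to1$, $u\to1$ uniformly on a neighborhood of $\overline\Omega$, since $h$ has no zero there. So for small $\mu$ the function
$$g(z)=\log u(z)-\log u(qz)$$
is holomorphic near $\overline\Omega$, with $g(0)=0$. On $\Gamma$ define
$$Y(z)=2\mu+g(z)+g(1/z).$$
Cauchy's formula and the symmetry of $\Gamma$ give
$$\langle Y\rangle=2\mu,\qquad \Big\langle Y(z)\frac{y}{z-y}\Big\rangle=g(y)\quad\text{for }y\in\Omega. \tag{4.5}$$
In the second identity, the term $g(1/z)$ contributes $\langle g(z)\,yz/(1-yz)\rangle$, which is zero because $1/y\notin\overline\Omega$.

For $z\in\Gamma$ and $j\ge1$, both $q^jz$ and $q^j/z$ lie in $\Omega$. Applying (4.5) at these points and using $Y(z)=Y(1/z)$, we get
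$$(\mathsf kY)(z)=\sum_{j\ge1}\big(g(q^jz)+g(q^j/z)\big)=\log u(qz)+\log u(q/z).$$
Dividing (4.4) by $u(qz)u(q/z)$ now yields $e^Y=1+\zeta Fe^{-\mathsf kY}$. Since $Y$ and $\zeta$ are small, $Y=Y_\zeta$. Moreover
$$2\mu=\zeta(\mu)Z_n+O(\mu^2).$$
Hence $Z_n\ne0$, and $\mu\mapsto\zeta$ is invertible near $0$.

It remains to recover the eigenvalue. By (4.2),
$$\frac{t(z)}{a(z)}=e^{\mu+g(z)}+O(\chi(z))\quad\text{as }z\to-\kappa.$$

For the six-vertex model, Proposition 3.1(5) gives $\Lambda_n=\mu+g(-\kappa)$. Using (4.5) and symmetrizing in $z\mapsto1/z$,
$$\Lambda_n=\frac12\Big\langle Y(z)\Big(1-\frac{\kappa}{z+\kappa}-\frac{\kappa z}{1+\kappa z}\Big)\Big\rangle=\frac{1-\kappa^2}2\Big\langle\frac Y\omega\Big\rangle .$$

For open ASEP, $\chi$ vanishes at $-1$ to order at least $3$. So Proposition 3.1(5) gives $e^{\mu+g(-1)}=1$ and $\Lambda_n=(1-q)g'(-1)/2$. By (4.5), $g'(y)=\langle Y(z)\,z/(z-y)^2\rangle$. Let $y\downarrow-1$ along the real axis. Since $Y=O(|F|)=O(|z+1|^2)$, dominated convergence gives $g'(-1)=\langle Y/\omega\rangle$.

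This proves (1.3) under (4.1). Its first-order term is $\Lambda_n'(0)Z_n=\nu Z_{n-1}$.

### 4.3 Proof of Theorem 1.2 for the remaining cases

*End of the proof of Proposition 4.1.* Condition (4.1) can be achieved by an arbitrarily small change of $q$. Such a change keeps $\Omega$ admissible and the eigenvalue simple. The Taylor coefficients of a simple eigenvalue are continuous in the matrix entries. Those of the function defined by (1.3) are continuous wherever $Z_n\ne0$. Both assertions therefore pass to the limit. ∎

*Proof of Theorem 1.2(i).* Admissible sets exist by Lemma 2.1. The eigenvalue is simple for every system size, by the Perron–Frobenius theorem. By (2.1), $Z_0\ne0$. The identities $E_{j,1}Z_j=\nu Z_{j-1}$, for $j=1,\dots,n$, then show that $Z_n\ne0$. Now apply Proposition 4.1. ∎

*Proof of Theorem 1.2(ii).* On the unit circle, $\langle\cdot\rangle$ is the uniform average and $F>0$ almost everywhere. The kernel $\mathsf k$ is smooth, real and symmetric. It annihilates constants and multiplies $z^m$ by $q^{|m|}/(1-q^{|m|})$ for $m\neq0$. So it is positive semidefinite.

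Suppose $(\zeta,Y)$ and $(\zeta',Y')$ are two solutions with the same $\mu$. Then almost everywhere
$$\log(e^Y-1)-\log(e^{Y'}-1)+\mathsf k(Y-Y')=\log(\zeta/\zeta').$$
Multiply by $Y-Y'$ and average. The right side gives zero, and the left side gives two nonnegative terms. Hence $Y=Y'$, and then $\zeta=\zeta'$.

For existence, put $V=\log\zeta-\mathsf kY$ and $\mathcal L(V)=\log(1+Fe^V)$. The system is equivalent to the single equation
$$V-\langle V\rangle+\mathsf k\mathcal L(V)+\langle\mathcal L(V)\rangle=2\mu$$
in the space of real continuous functions. The left side is real analytic in $V$, and its derivative is the identity plus a compact operator.

Let $m=Fe^V/(1+Fe^V)$, which is positive almost everywhere. An element $\phi$ of the kernel of the derivative satisfies $\langle m\phi\rangle=0$ and $\phi-\langle\phi\rangle+\mathsf k(m\phi)=0$. Multiplying by $m\phi$ and averaging gives $\langle m\phi^2\rangle\le0$, so $\phi=0$. By the implicit function theorem, the set of $\mu>0$ that admit a solution is open, and the solution is analytic in $\mu$.

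This set is also closed in $(0,\infty)$. Indeed, $Y\ge0$ and $\langle Y\rangle=2\mu$ bound $\mathsf kY$ in $C^1$. The constraint $\langle\mathcal L(V)\rangle=2\mu$ then confines $\log\zeta$ to a compact set, and the Arzelà–Ascoli theorem applies. The set contains all small $\mu>0$ by Lemma 2.2, so it is all of $(0,\infty)$.

Since $F/\omega$ is continuous, $\langle Y/\omega\rangle$ is analytic in $\mu>0$. It agrees with $2\Lambda_n/\nu$ for small $\mu$ by part (i), and hence for all $\mu>0$. ∎

## 5 Proof of the asymptotic theorem

Throughout this section $\kappa=1$. We replace $(A,C)$ by
$$(Ae^{-\eta},Ce^{-\eta})\ \text{ in cases (i) and (ii)},\qquad (A_ne^{-\eta/\sqrt n},C_ne^{-\eta/\sqrt n})\ \text{ in case (iii)},$$
where $\eta\in\mathbb C$, $|\eta|\le r_0$, and $r_0<\pi/8$ is small. The perturbed parameters are still written $A,C$. In case (iii) we also write $\mathsf a,\mathsf c$ for $\mathsf a+\eta,\mathsf c+\eta$.

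In cases (i) and (ii), call $\eta$ *regular* if $A^2,C^2,AC\notin\mathcal Q$. In case (iii), call it regular if $\mathsf a,\mathsf c,\mathsf a+\mathsf c\ne0$. For small $r_0$, every $\eta\ne0$ in the disc is regular.

In Sections 5.1 and 5.2, $\eta$ is regular and $\Lambda_n$ denotes the function defined by (1.3). All estimates there are locally uniform in $\eta$. Section 5.3 returns to $\eta=0$.

### 5.1 Asymptotics at the edge

We treat case (iii). Put $\lambda=n^{-1/2}$ and $z=e^{-\lambda x}$.

In the $x$-plane, start from the right half-plane. Add small discs around those of $\mathsf a,\mathsf c$ that have nonpositive real part, and remove the opposite discs. Let $\mathcal C$ be the boundary, oriented so that the set lies on its right. For real parameters this is the contour in (1.4).

The image of this set under $x\mapsto e^{-\lambda x}$, restricted to $|\mathrm{Im}\,x|\le\pi/\lambda$ and completed by $0$, differs from the unit disc only within distance $O(\lambda)$ of $1$. So for large $n$ it is admissible and $\mathsf k$ is uniformly bounded. Moreover
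$$\langle f\rangle=\lambda\int_{\mathcal C,\ |\mathrm{Im}\,x|\le\pi/\lambda}f(e^{-\lambda x})\frac{dx}{2\pi i}.$$

For fixed $x$ we have
$$(\omega/4)^n=\cosh^{2n}(\lambda x/2)\to e^{x^2/4},\qquad (1-z^2)(1-z^{-2})\sim-4\lambda^2x^2.$$
If $\mathsf a$ is finite, then $(1-Az)(1-A/z)\sim\lambda^2(\mathsf a^2-x^2)$, and this product has modulus at least $c\lambda^2$ on the contour. The same holds for $C$. The product of the remaining factors of $w$ is uniformly bounded on the contour and tends to a positive constant.

So there are constants $\gamma_n>0$, independent of $\eta$, such that $\Psi_n=F/\gamma_n$ satisfies
$$\Psi_n(e^{-\lambda x})\to\Phi(x),\qquad |\Psi_n(e^{-\lambda x})|\le K|x|^2\,|\cosh(\lambda x/2)|^{2n}. \tag{5.1}$$
On the imaginary axis, $|\cosh(\lambda x/2)|^{2n}\le e^{-|x|^2/4}$. Hence Lemma 2.2 applies to $\Psi_n$, after a rescaling of $\zeta$.

Now use $1/\omega=\frac14-\frac14\tanh^2(\lambda x/2)$. The bound (5.1) absorbs the pole of $\tanh^2$ at the ends of the contour. By Lemma 2.2 and dominated convergence, uniformly for $|\zeta|\le\zeta_0$,
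$$\sqrt n\,\mu\to\frac12\int_{\mathcal C}\log(1+\zeta\Phi)\frac{dx}{2\pi i},$$
$$n^{3/2}\Big(\frac{\Lambda_n}{1-q}-\frac\mu4\Big)\to-\frac1{32}\int_{\mathcal C}x^2\log(1+\zeta\Phi)\frac{dx}{2\pi i}. \tag{5.2}$$

To invert the first relation we need $I_0=\int_{\mathcal C}\Phi\,dx/(2\pi i)$ to be nonzero. Put
$$\mathfrak m(\mathsf a)=\frac2{\sqrt\pi}\int_0^\infty s\,e^{-s^2-\mathsf as}\,ds.$$
For $\mathsf a>0$ this equals $\frac1\pi\int_0^\infty y^2e^{-y^2/4}(\mathsf a^2+y^2)^{-1}dy$. By partial fractions and analytic continuation,
$$(\mathsf a+\mathsf c)I_0=\frac{\mathfrak m(\mathsf a)-\mathfrak m(\mathsf c)}{\mathsf c-\mathsf a}\quad\text{if both parameters are finite}. \tag{5.3}$$
If only $\mathsf a$ is finite then $I_0=\mathfrak m(\mathsf a)$, and symmetrically for $\mathsf c$. If neither is finite then $I_0=2/\sqrt\pi$.

The right side of (5.3) is one half of the normalizing constant $\mathcal H(\mathsf a/\sqrt2,\mathsf c/\sqrt2)$ of [WY]. All these expressions are entire, and they are positive for real parameters because $\mathfrak m$ is positive with negative derivative. So they have no zero in $|\eta|\le r_0$ when $r_0$ is small.

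Inverting the first relation in (5.2), we conclude that, uniformly for $\sigma$ in a fixed disc,
$$n^{3/2}\Big(\frac{\Lambda_n(\sigma/\sqrt n)}{1-q}-\frac{\sigma}{4\sqrt n}\Big)\to G_{\mathsf a,\mathsf c}(\sigma). \tag{5.4}$$
We have also shown that $(AC)_\infty Z_n$, multiplied by suitable positive constants, converges to a function of $\eta$ that extends holomorphically and without zeros to the whole disc. When both parameters are finite, this uses $(AC)_\infty\sim\lambda(\mathsf a+\mathsf c)(q)_\infty$.

### 5.2 Asymptotics at the largest atom

We treat cases (i) and (ii). Formula (1.3) is symmetric in $A$ and $C$, so we may assume $|A|\ge|C|$. Then $w$ has a pole at $A$ of order $m$, where $m=1$ in case (i) and $m=2$ in case (ii). Let
$$R_A=\lim_{z\to A}\big(\log(z/A)\big)^m w(z).$$
From the definition of $w$,
$$(AC)_\infty R_A=\frac{(A^{-2})_\infty}{(q,\,s,\,AB,\,B/A,\,AD,\,D/A)_\infty}, \tag{5.5}$$
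with $s=C/A$ in case (i) and $s=q$ in case (ii). The right side is holomorphic and nonzero for $|\eta|\le r_0$.

Take the set of Lemma 2.1. Shrink $D_A$, and its inverse accordingly, to the disc bounded by
$$\gamma=\{Ae^{x/n}:|x|=1\}.$$
Let $\Gamma'$ be the part of the boundary other than $\gamma$ and $\gamma^{-1}$.

The point $A$ has the largest modulus in $S$. Hence multiplication by $q^j$, $j\ge1$, maps the compact set $\Gamma'\cup\overline{D_A}\cup\overline{D_A^{-1}}$, formed with the original discs, into the original $\Omega$ and away from itself. It follows that the new set is admissible, that $\mathsf k$ is bounded uniformly in $n$, and that $\mathsf kY$ extends holomorphically to the inside of $\gamma$.

For small $r_0$ and $\varepsilon$ we have $|\omega|\le e^{-c}|\omega(A)|$ on $\Gamma'$. Put $\Psi_n=F/(R_An^m\omega(A)^n)$ and $b=(A-1)/(A+1)$. Then $\Psi_n$ and $\Psi_n/\omega$ are $O(e^{-cn})$ on $\Gamma'$, while
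$$\Psi_n(Ae^{x/n})\to e^{bx}x^{-m}\quad\text{uniformly on }|x|=1.$$
In particular
$$Z_n\sim2R_A(bn)^{m-1}\omega(A)^n. \tag{5.6}$$

Lemma 2.2 applies with $\lambda=1/n$. Since $Y(z)=Y(1/z)$, we have, uniformly for $|\zeta|\le\zeta_0$,
$$\mu=\oint_\gamma Y\frac{dz}{2\pi iz}+O(e^{-cn}),\qquad \frac{\Lambda_n}{1-q}=\oint_\gamma\frac{Y\,dz}{2\pi i(1+z)^2}+O(e^{-cn}). \tag{5.7}$$
Also $n\mu$ converges to $\oint_{|x|=1}\log(1+\zeta e^{bx}x^{-m})\,dx/(2\pi i)$, whose derivative at $\zeta=0$ is $b^{m-1}\ne0$. So $\zeta$ is a holomorphic function of $\sigma=n\mu$ on a disc that does not depend on $n$.

We shall use the following form of the argument principle. Suppose $\mathcal R$ is meromorphic inside a circle and $|\mathcal R-1|<1$ on it. Then $\mathcal R$ has as many zeros as poles inside, and for holomorphic $\varphi$,
$$\oint\varphi'\log\mathcal R\,\frac{dz}{2\pi i}=\sum_{\text{poles}}\varphi-\sum_{\text{zeros}}\varphi. \tag{5.8}$$

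**Case (i).** For $\zeta\ne0$, the function $1+\zeta\Psi_ne^{-\mathsf kY}$ has one pole inside $\gamma$, at $A$, and so it has one zero $z_1$. By (5.7) and (5.8), up to errors $O(e^{-cn})$,
$$\mu=\log\frac{A}{z_1},\qquad \frac{\Lambda_n}{1-q}=\frac1{1+z_1}-\frac1{1+A}.$$
Eliminating $z_1$, we find for some $\sigma_0>0$ that
$$\frac{\Lambda_n(\mu)}{1-q}=\frac1{1+Ae^{-\mu}}-\frac1{1+A}+O(e^{-cn}),\qquad|\mu|\le\sigma_0/n. \tag{5.9}$$

**Case (ii).** Let $x_\pm$ be the two zeros of $x^2+\zeta e^{bx}$ in the unit disc. On $\gamma$,
$$\frac1{\omega(z)}=\frac1{\omega(A)}\Big(1-\frac{bx}n+O(n^{-2})\Big).$$
By Lemma 2.2, (5.7) and (5.8),
$$n\mu\to-(x_++x_-),\qquad n^2\Big(\frac{\Lambda_n}{1-q}-\frac\mu{\omega(A)}\Big)\to\frac{b}{\omega(A)}\cdot\frac{x_+^2+x_-^2}2.$$
For small $\zeta$, the numbers $x_\pm e^{-bx_\pm/2}$ are the two square roots of $-\zeta$, so their sum is zero. Writing $x_\pm=-\sigma/2\pm iy$, this says $\sigma=2y\tan(by/2)$. Also $(x_+^2+x_-^2)/2=\sigma^2/4-y^2$. Since $\omega(A)=(1+A)^2/A$, we obtain, uniformly for $\sigma$ in a fixed disc,
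$$n^2\Big(\frac{\Lambda_n(\sigma/n)}{1-q}-\frac{A\sigma}{n(1+A)^2}\Big)\to G_A(\sigma). \tag{5.10}$$

### 5.3 Proof of Theorem 1.4 for all parameters

Let $E_{n,k}(\eta)$ be the $k$-th derivative at $\mu=0$ of the eigenvalue of $\mathsf M$ that vanishes at $\mu=0$. It is meromorphic in $\eta$. Indeed, it is a polynomial in the rates divided by a power of the derivative at $0$ of the characteristic polynomial of $\mathsf M|_{\xi=1}$. That derivative is nonzero for real $\eta$, by the Perron–Frobenius theorem.

**Lemma 5.1.** *For all large $n$ and all $k$, the function $E_{n,k}(\eta)$ is holomorphic on $|\eta|\le r_0$. On $|\eta|=r_0$ it is the $k$-th derivative at $0$ of the function defined by (1.3).*

*Proof.* By (2.2), $(AC)_\infty Z_n$ extends holomorphically to the disc $|\eta|\le r_0$. Multiply it by the appropriate zero-free factor: a constant in case (iii), and $n^{1-m}\omega(A)^{-n}$ in cases (i) and (ii).

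By the end of Section 5.1, or by (5.5) and (5.6), the product converges uniformly on $|\eta|=r_0$. Its limit is holomorphic and zero-free on the closed disc. By the maximum principle the convergence holds on the whole disc. So for large $n$, $(AC)_\infty Z_n$ has no zero there.

At real $\eta$, the function $E_{n,k}$ has no pole, as noted above. At nonreal $\eta$, each of $A^2,C^2,AC$ is zero or nonreal, so Lemma 2.1 provides an admissible set. Since $Z_n\ne0$, the Taylor coefficients of (1.3) are holomorphic near this $\eta$. By Proposition 4.1 they agree with those of the eigenvalue outside the discrete set where the eigenvalue is not simple. Hence $E_{n,k}$ has no pole at $\eta$, and the two agree there as well. At $\eta=\pm r_0$, Proposition 4.1 applies directly. ∎

*Proof of Theorem 1.4.* The circle $|\eta|=r_0$ is compact and consists of regular points. So (5.4), (5.9) and (5.10) hold uniformly on it. By Cauchy's estimates and Lemma 5.1, the three assertions of the theorem hold uniformly on this circle for the perturbed parameters. In case (i), the factor $n^k$ from Cauchy's estimate is absorbed by decreasing $c$.

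In cases (i) and (ii), both sides are holomorphic on the disc. The maximum principle gives the result at $\eta=0$.

In case (iii), the rescaled cumulants are holomorphic on the disc and converge uniformly on its boundary. So they converge on the whole disc to a holomorphic function. By (5.4), its value at each regular $\eta$ is the $k$-th derivative at $0$ of the function (1.4) for the perturbed parameters. This proves that the limit defining $G^{(k)}_{\mathsf a,\mathsf c}(0)$ exists, and gives the result at $\eta=0$. ∎

## Appendix A. Crossing symmetry

We prove Proposition 3.1(1). The argument is the usual one for open spin chains, written in our normalization.

Put $z'=1/(qz)$ and $\epsilon=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$. From (3.4),
$$R_{j0}(x)=-x\,\epsilon_0\,R_{0j}\big(1/(qx)\big)^{t_0}\,\epsilon_0^{-1}\,\mathrm{diag}(q,1)_j ,$$
where $t_0$ is transposition in the space $0$.

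Let $L_0(z)=R_{0n}(z/\theta_n)\cdots R_{01}(z/\theta_1)$. Substituting the last identity in the definition of $T$ and writing out the trace gives
$$T(z)=(1-qz^2)\,z^n\,\mathcal S(z)\,\mathsf G,\qquad \mathcal S(z)=l(z)\,L_a(z)L_b(z')\,v(z).$$
Here $\mathsf G=\prod_j\big(-\theta_j\,\mathrm{diag}(q,1)_j\big)$ does not depend on $z$, and $a,b$ label two auxiliary spaces. The row and column vectors are
$$l(z)=(-\tilde K_{10},\ \tilde K_{00},\ -\tilde K_{11},\ \tilde K_{01}),\qquad v(z)=(-K_{01},\ K_{00},\ -K_{11},\ K_{10})^{\mathsf T},$$
with entries
$$K(z)=\begin{pmatrix}(1+CD)z^2-(C+D)z&-CD(1-z^2)/\xi\\ \xi(1-z^2)&1+CD-(C+D)z\end{pmatrix},$$
$$\tilde K(z)=\begin{pmatrix}1+AB-q(A+B)z&1-q^2z^2\\-AB(1-q^2z^2)/q&q(1+AB)z^2-(A+B)z\end{pmatrix}.$$

The matrix $\check R(x)$ multiplies the coordinates $00$ and $11$ by $1-qx$. On the coordinates $(01,10)$ it acts by $\begin{pmatrix}1-q&1-x\\q(1-x)&(1-q)x\end{pmatrix}$. Direct multiplication gives
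$$\check R(qz^2)\,v(z)=-q^2z^2(1-z^2)\,v(z'),\qquad l(z')\,\check R(qz^2)=-z^{-2}(1-z^2)\,l(z).$$

Since $z/z'=qz^2$, the Yang–Baxter equation gives
$$\check R_{ab}(qz^2)\,L_a(z)L_b(z')=L_a(z')L_b(z)\,\check R_{ab}(qz^2).$$
Multiply by $l(z')$ on the left and $v(z)$ on the right. This yields $\mathcal S(z)=q^2z^4\mathcal S(z')$, which is the identity $T^\dagger=T$. ∎
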